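\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\demi}{\tfrac12}
\newcommand{\sums}{\sideset{}{^*}\sum}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Kl}{Kl}
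\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Reel}{Re}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Analytic ranks at the limit of the large sieve]
{Analytic ranks at the limit of the large sieve\\[2mm]
The case of twisted $L$-functions of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounds for the analytic rank in a family of $L$-functions are usually
derived from an asymptotic formula, with power saving, for a twisted
second moment. For families of Dirichlet twists, we show that a large
sieve inequality is enough, even when it only just reaches the length of
the approximate functional equation and leaves no room for a mollifier.

We then consider the twists of an arbitrary cusp form on $\GL_4$ over
$\Qq$ by the primitive characters of conductor about $Q$, for which no
such formula is known. We prove unconditionally that:
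\begin{itemize}
\item the analytic rank has a bounded exponential moment;
\item so does the number of zeros within $1/\log Q^2$ of the central point;
\item a positive proportion of the twists have analytic rank at most one.
\end{itemize}
In particular, the analytic rank of a modular abelian surface over the
$q$-th cyclotomic field is $O(q)$ on average.
\end{abstract}

\maketitle

\section{Analytic ranks in families of $L$-functions}

\subsection{General introduction}

An $L$-function of conductor $C$ vanishes to order $O(\log C)$ at the
central point. In a natural family, this order is expected to be almost
always as small as the functional equation allows. The standard approach
to such statements goes back to Selberg~\cite{Se}: one multiplies the
$L$-function by a mollifier and computes the mean square of the product.
The memoir of Blomer, Fouvry, Kowalski, Michel, Mili\'cevi\'c and
Sawin~\cite{BFKMMS} describes this theory in general. Its hypothesis is a
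power-saving asymptotic formula for the twisted first and second moments.
Its conclusions include a positive proportion of non-vanishing and,
following Heath-Brown and Michel~\cite{HM}, exponential tails for the
analytic rank.

Families whose size is the square root of the conductor are a limiting
case. The large sieve gives a sharp upper bound for their second moment,
but it loses a power of $C$ as soon as a mollifier of length
$C^{\epsilon}$ is inserted. The twists of a modular form to a prime
modulus form such a family. In~\cite{BFKMMS} the difficulty is overcome
with shifted convolution sums and bilinear forms in Kloosterman sums,
which are tools specific to degree two.

If one also averages over the modulus, degree three comes within range
(see~\cite{CKLT}), and the limiting case is degree four. The second moment
is then the cuspidal analogue of the eighth moment of Dirichlet
$L$-functions. That moment has been evaluated only after a further average
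along the critical line, and without a power saving~\cite{CLMR}. What is
known at the central point is the theorem of Radziwi\l\l\ and
Yang~\cite{RY}, which builds on work of Luo~\cite{Luo}: among the
$\asymp Q^2$ twists of conductor $\asymp Q$, at least $Q^2/(\log Q)^4$ do
not vanish. We know of no earlier result which bounds the analytic rank,
independently of $Q$, for a positive proportion of this family.

In this paper we obtain the exponential tail bound from the large sieve
alone, and thus extend it to degree four.

\subsection{The family of twists of a fixed cusp form}

We fix a unitary cuspidal automorphic representation $\pi$ of $\GL_d$ over
$\Qq$, of conductor $r$. We do not assume that $\pi$ is self-dual or
cohomological, or that it satisfies the Ramanujan conjecture. For $Q\geq2$
we put
$$
N=Q^{d/2},\qquad \cL=\log N .
$$
Let $\cF$ be a non-empty set of primitive Dirichlet characters whose
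conductors lie in $[Q,2Q]$ and are coprime to $r$. We write $\PP$ and
$\EE$ for the uniform probability and expectation on $\cF$. The conductor
of $\pi\otimes\chi$ is $\asymp N^2$ for $\chi\in\cF$. Our only hypothesis
on $\cF$ is that
\begin{equation}\label{LS}
\EE\Bigl|\sum_{n\leq X}c_n\chi(n)\Bigr|^2\leq
\Delta\Bigl(1+\frac XN\Bigr)\sum_{n\leq X}|c_n|^2
\end{equation}
for some constant $\Delta$, all $X\geq1$ and all complex numbers $c_n$.

The main example is the set $\cF_Q$ of \emph{all} primitive characters
with conductor in $[Q,2Q]$ coprime to $r$. We have $|\cF_Q|\asymp Q^2$ for
large $Q$. By the large sieve~\cite[Th.~7.13]{IK}, this family
satisfies~\eqref{LS} for $d\leq4$, with $\Delta$ depending only on~$r$.

\subsection{Bounds on the analytic rank}

Let $\rk_{an}(\pi\otimes\chi)$ be the order of vanishing of
$L(s,\pi\otimes\chi)$ at $s=\demi$. Let $n_\chi(\rho)$ be the number of
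its zeros, with multiplicity, in the disc $|s-\demi|\leq\rho/\cL$.

\begin{theorem}\label{th-rank}
Assume that $\cF$ satisfies~\eqref{LS}. There exists $c>0$, depending only
on $\pi$, such that
\begin{equation}\label{eq-tail}
\PP\bigl(n_\chi(\rho)>30\rho\bigr)\ll_{\pi,\Delta}e^{-\rho/600}
\qquad(1\leq\rho\leq c\cL)
\end{equation}
and
\begin{equation}\label{eq-exp}
\EE\exp\bigl(c\rk_{an}(\pi\otimes\chi)\bigr)\leq
\EE\exp\bigl(c\,n_\chi(1)\bigr)\ll_{\pi,\Delta}1 .
\end{equation}
In particular, for every unitary cuspidal $\pi$ on $\GL_4$, we have
$$
\sum_{\substack{q\leq Q\\(q,r)=1}}\ \sums_{\chi\bmod q}
\exp\bigl(c\rk_{an}(\pi\otimes\chi)\bigr)\ll_\pi Q^2 .
$$
\end{theorem}

Call an abelian surface over $\Qq$ \emph{modular} if its normalized
$L$-function is a product of standard $L$-functions of unitary cuspidal
representations. The Weil restriction of any elliptic curve over a real
quadratic field is an example, by~\cite{FLS} and automorphic
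induction~\cite{AC}.

\begin{corollary}\label{cor-surface}
Let $\mathcal A$ be a modular abelian surface over $\Qq$, of conductor
$r$. Then
$$
\sum_{\substack{q\leq Q\\(q,r)=1}}
\rk_{an}\bigl(\mathcal A/\Qq(\mu_q)\bigr)\ll_{\mathcal A}Q^2 .
$$
\end{corollary}

\begin{remark}
(1) For $d=2$ we may take for $\cF$ the $\varphi^*(q)$ primitive
characters to a single modulus $q=Q$, with
$\Delta=\varphi(q)/\varphi^*(q)$. For prime $q$, the bound for the rank is
then~\cite[Th.~1.13]{BFKMMS}. The proof given here needs neither shifted
convolution sums nor Kloosterman sums.

(2) The quadratic twists of an elliptic curve are another family in the
limiting position. A recent preprint~\cite{OA} shows that their mean
analytic rank is $\demi$, which requires control of the large ranks. This
is the closest result to Theorem~\ref{th-rank} that we know of. We have
not compared the proofs, and the methods may overlap.
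\end{remark}

\subsection{A positive proportion of twists of rank at most one}

Let $\Lambda(s,\pi\otimes\chi)$ denote the completed $L$-function.

\begin{theorem}\label{th-prop}
Let $d=4$. There exists $c>0$, depending only on $\pi$, such that for all
large $Q$, at least $cQ^2$ characters $\chi\in\cF_Q$ satisfy
$$
\Lambda'(\demi,\pi\otimes\chi)\neq0\qquad\text{and}\qquad n_\chi(c)\leq1 .
$$
In particular, a positive proportion of the twists of $\pi$ have analytic
rank at most one.
\end{theorem}

\begin{remark}
One expects $L(\demi,\pi\otimes\chi)\neq0$ for almost all $\chi$. We do
\emph{not} prove this for a positive proportion, and we do not improve the
count of non-zero central values in~\cite{RY}. As explained below, our
method controls differences of two values of $\Lambda$, but not a single
value.
\end{remark}

\subsection{Mollified moment estimates}

The approximate functional equation expresses
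$L(\demi,\pi\otimes\chi)$ through a sum of length $N$. We cut this sum
into pieces $D_j$ on which $\log(N/n)\asymp h_j=2^{-j}\cL$. The whole sum
cannot be mollified within the range of~\eqref{LS}, but the piece $D_j$
can absorb a mollifier $M_j$ of length $e^{h_j/100}$.

It remains to pass from the various $M_j$ to a common mollifier $M$, whose
length is a small power of $N$. We use a short polynomial $A_j$ such that
$A_jM_j$ is close to $1$ for most $\chi$, so that
$$
|D_jM|\leq2\,|D_jM_j|\,|A_jM| .
$$
Both products on the right have length at most $N$. This step costs a
factor of about $2^{2j/3}$, which cannot be summed over $j$. However, in a
\emph{difference} $\Lambda(s)-\Lambda(\demi)$ with $s$ close to $\demi$,
the piece $D_j$ carries a weight of size $2^{-j}$, and the sum converges.
Differences suffice to count zeros in a disc, because the presence of one
zero allows us to recover the values from their differences.

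Cutting at doubly exponential scales is familiar from the work of
Harper~\cite{Ha} and of Radziwi\l\l\ and Soundararajan~\cite{RS}, where it
is applied to the primes. The fact that differentiation gives less weight
to the end of the approximate functional equation is also well known (see,
e.g., Petrow~\cite{Pe}). Theorem~\ref{th-prop} requires in addition some
cancellation from the root numbers. We obtain it by factoring the modulus,
as Radziwi\l\l\ and Yang do in~\cite[Prop.~1]{RY}.

\subsection*{Outline of the paper}

Section~\ref{sec-prelim} collects the facts on $L$-functions that we use.
Section~\ref{sec-sums} contains the estimate for sums of root numbers,
which is needed only in Section~\ref{sec-prop}. The mollified estimates
are proved in Section~\ref{sec-moll}. Theorem~\ref{th-rank} and its
corollary are proved in Section~\ref{sec-rank}, and Theorem~\ref{th-prop}
in Section~\ref{sec-prop}.

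\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and conventions}

Implied constants may depend on $\pi$ and $\Delta$; any other dependence
is indicated. We assume that $Q$ is large, since Theorem~\ref{th-rank} is
trivial for bounded $Q$. We write $e(x)=e^{2\pi ix}$, and
$$
\varepsilon_\chi=q^{-1/2}\sum_{a\bmod q}\chi(a)e(a/q)
$$
is the normalized Gauss sum. A star restricts a sum to primitive
characters.

For a formal series $D=\sum_nc_n\chi(n)$, we put
$\|D\|^2=\sum_n|c_n|^2$. Such series are multiplied by Dirichlet
convolution. We say that $D$ has \emph{length} at most $X$ if $c_n=0$ for
$n>X$. Thus~\eqref{LS} gives
\begin{equation}\label{LS2}
\EE|D|^2\ll\|D\|^2\quad\text{if $D$ has length at most $N$.}
\end{equation}
We fix a smooth even function $V\colon\Rr\to[0,1]$, supported in $[-1,1]$
and equal to $1$ on $[-\demi,\demi]$.

\subsection{Standard $L$-functions and their twists}

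We write
$$
L(s,\pi)=\prod_p\prod_{i=1}^d\Bigl(1-\frac{\alpha_i(p)}{p^s}\Bigr)^{-1}
=\sum_{n\geq1}\frac{\lambda(n)}{n^s},\qquad
\frac1{L(s,\pi)}=\sum_{n\geq1}\frac{\mu_\pi(n)}{n^s},
$$
and $a(p^k)=\sum_i\alpha_i(p)^k$. Let $\chi$ be primitive modulo $q>1$,
with $(q,r)=1$. Then $L(s,\pi\otimes\chi)=\sum\lambda(n)\chi(n)n^{-s}$,
and
$$
\Lambda(s,\pi\otimes\chi)=(rq^d)^{s/2}L_\infty(s)L(s,\pi\otimes\chi)
$$
is entire and bounded in vertical strips. Here $L_\infty(s)$ is a product
of $d$ shifts of $\Gamma_{\Rr}(s)$, which depends only on $\pi$ and
$\chi(-1)$. The function $\Lambda(s,\pi\otimes\chi)$ equals
$\overline{\Lambda(1-\bar s,\pi\otimes\chi)}$ times a root number. This
root number is $\chi(r)\varepsilon_\chi^d$ times a factor of modulus one
depending only on $\pi$, $q$ and $\chi(-1)$ (see~\cite{BR}).

By the bounds towards the Ramanujan conjecture~\cite{LRS,MS}, there is
$0<\delta<\frac14$ such that
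\begin{equation}\label{eq-ram}
|\alpha_i(p)|\leq p^{1/2-2\delta}\quad\text{for all $p$ and $i$,}
\end{equation}
and such that $L_\infty(s)$ is holomorphic for
$\Reel s\geq\demi-\delta$. We fix a number
$H_0\geq\max(1/\delta,\log r)$. We also recall that the number of zeros of
$\Lambda(s,\pi\otimes\chi)$ with $|s-\demi|\leq1$ is $O(\log q)$
(see~\cite[Prop.~5.7]{IK}).

\subsection{The Rankin--Selberg $L$-function}

The Euler product
$$
T(s)=\prod_{p\nmid r}\prod_{i,j}
\Bigl(1-\frac{\alpha_i(p)\overline{\alpha_j(p)}}{p^s}\Bigr)^{-1}
=\sum_{n\geq1}\frac{b(n)}{n^s}
$$
converges for $\Reel s>1$. It continues to $\Reel s\geq1$, where its only
singularity is a simple pole at $s=1$ (Jacquet and Shalika~\cite{JS}).
Cauchy's identity for Schur functions gives $b(n)\geq|\lambda(n)|^2$ for
$(n,r)=1$. By the Wiener--Ikehara theorem, and~\eqref{eq-ram} at the
primes dividing $r$, we have
\begin{equation}\label{eq-RS}
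\sum_{n\leq x}b(n)\asymp x,\qquad\sum_{n\leq x}|\lambda(n)|^2\ll x
\qquad(x\geq1).
\end{equation}

Put $\beta(p^k)=|a(p^k)|^2/(kp^k)$ for $p\nmid r$ and $k\geq1$, and
$\beta(n)=0$ for all other $n$. For $x>0$ we have
$\sum_n\beta(n)n^{-x}=\log T(1+x)$ and $T(1+x)\asymp1+1/x$. Hence, for
$x>0$ and $y\geq0$,
\begin{equation}\label{eq-mertens}
\sum_n\beta(n)\bigl(n^{-x}-n^{-x-y}\bigr)\leq\log(1+y/x)+O(1).
\end{equation}
Since $\min(1,t)^2\leq2(1-e^{-t})$ for $t\geq0$, it follows that
\begin{equation}\label{eq-mertens2}
\sum_n\beta(n)n^{-x}\min(1,y\log n)^2\ll1+\log(1+y/x).
\end{equation}

Call an integer \emph{$H$-smooth} if all its prime factors are at most
$e^H$, and \emph{$H$-rough} if they all exceed $e^H$.

\begin{lemma}\label{lm-rough}
Uniformly for $H\geq H_0$ and $X\in\Rr$, we have
$$
\sum_{\substack{m\ H\text{-rough}\\X<\log m\leq X+H}}
\frac{|\lambda(m)|^2}{m}\ll1 .
$$
\end{lemma}

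\begin{proof}
These integers $m$ are coprime to $r$, so $|\lambda(m)|^2\leq b(m)$.
Multiply the sum by $\sum_{l\leq e^H}b(l)/l$, which is $\gg H$. The
integers $l$ and $m$ are coprime and are determined by their product. The
result is therefore at most $\sum_{X<\log n\leq X+2H}b(n)/n\ll H$.
\end{proof}

\subsection{A consequence of the functional equation}

For $\chi\in\cF$ of conductor $q$, put
$$
\gamma(w)=\Bigl(\frac{rq^d}{N^2}\Bigr)^{w/2}
\frac{L_\infty(\frac12+w)}{L_\infty(\frac12)},\qquad
Z(w)=N^w\gamma(w)L(\demi+w,\pi\otimes\chi),
$$
and let $F(z)=Z(z/\cL)$. By Stirling's formula, uniformly in $\chi$,
\begin{equation}\label{eq-gamma}
\begin{aligned}
\gamma(\sigma+it)&\ll e^{-|t|/2}&&(-\delta\leq\sigma\leq1),\\
\gamma(w)&=1+O(|w|)&&(|w|\leq\delta/2).
\end{aligned}
\end{equation}
The function $Z(w)$ is a non-zero constant multiple of
$\Lambda(\demi+w,\pi\otimes\chi)$. It satisfies
$Z(w)=\omega(\chi)\overline{Z(-\bar w)}$, where $|\omega(\chi)|=1$.
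Separating the two parities, we may write
\begin{equation}\label{eq-root}
\omega(\chi)=\bigl(\xi_q\chi(r)+\xi'_q\chi(-r)\bigr)\varepsilon_\chi^d,
\qquad|\xi_q|,|\xi'_q|\leq1,
\end{equation}
with $\xi_q$ and $\xi'_q$ independent of $\chi\bmod q$.

For a smooth function $g$ on $[0,2]$, we define
$$
S(g)=\sum_{n\leq N}\frac{\lambda(n)\chi(n)}{\sqrt n}\,
g\Bigl(1-\frac{\log n}{\cL}\Bigr).
$$
We put $g_z(x)=(e^{zx}-1)/z$, with $g_0(x)=x$. Note that $g_z(0)=0$.

\begin{lemma}\label{lm-afe}
There is a function $\Omega\geq0$ on $\cF$, with $\EE\,\Omega^2\ll1$, such
that for all complex $z$ with $|z|\leq\delta\cL/2$ we have
$$
\frac{F(z)-F(0)}{z}=\gamma(z/\cL)S(g_z)
-\omega(\chi)\overline{\gamma(-\bar z/\cL)S(g_{-\bar z})}+O(\cE),
$$
where $\cE=(|S(1)|+\Omega)/\cL$. For $z=0$, the left-hand side means
$F'(0)$.
\end{lemma}

\begin{proof}
By continuity, we may assume that $u=z/\cL$ is non-zero. Let
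$$
I(u)=\frac1{2\pi i}\int_{(1)}\frac{Z(w)\,dw}{w(w-u)} .
$$
Moving the line to $\Reel w=-1$ and applying the functional equation, we
get
$$
\frac{Z(u)-Z(0)}u=I(u)-\omega(\chi)\overline{I(-\bar u)} .
$$
Expand the Dirichlet series in $I(u)$, and for $n\leq N$ move the line to
$\Reel w=-\delta$. The residues of $\gamma(w)(N/n)^w/(w(w-u))$ add up to
$$
\gamma(u)\frac{(N/n)^u-1}{u}+\frac{\gamma(u)-1}{u}.
$$
By~\eqref{eq-gamma}, this gives
$I(u)=\cL\gamma(u)S(g_z)+O(|S(1)|+\Omega)$, where
$$
\Omega=\int_\Rr e^{-|t|/2}\Bigl(
\Bigl|\sum_{n\leq N}\frac{\lambda(n)\chi(n)}{\sqrt n}
\Bigl(\frac Nn\Bigr)^{-\delta+it}\Bigr|
+\Bigl|\sum_{n>N}\frac{\lambda(n)\chi(n)}{\sqrt n}
\Bigl(\frac Nn\Bigr)^{1+it}\Bigr|\Bigr)dt .
$$
By~\eqref{LS} and~\eqref{eq-RS}, the first sum has mean square $O(1)$, and
the part of the second with $2^iN<n\leq2^{i+1}N$ has mean square
$O(2^{-i})$. Minkowski's inequality gives $\EE\,\Omega^2\ll1$.
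\end{proof}

\section{Algebraic exponential sums}\label{sec-sums}

\subsection{Bounds for Kloosterman sums}

For squarefree $q$, put
$$
\kappa_q(x)=q^{-1/2}\sums_{\chi\bmod q}\varepsilon_\chi^3\chi(x).
$$
This vanishes unless $(x,q)=1$, and $\sum_{x\bmod q}|\kappa_q(x)|^2\leq q$
by orthogonality. The factorization of Gauss sums gives
\begin{equation}\label{eq-crt}
\kappa_{ps}(x)=\kappa_p(xs^3)\kappa_s(xp^3)\qquad(p\nmid s).
\end{equation}
For $p\nmid x$, opening the Gauss sums gives
$\kappa_p(x)=(1-p^{-1})\Kl_3(\bar x;p)+p^{-2}$, where
$$
\Kl_3(y;p)=\frac1p\sum_{y_1y_2y_3\equiv y\bmod p}
e\Bigl(\frac{y_1+y_2+y_3}p\Bigr).
$$
We use two consequences of Deligne's work~\cite{De}. The first is the
bound $|\Kl_3(y;p)|\leq3$, which implies $|\kappa_q(x)|\leq q^{o(1)}$. The
second is that
\begin{equation}\label{eq-corr}
\sum_{t\bmod p}\kappa_p(\ell_1(t))\overline{\kappa_p(\ell_2(t))}\ll\sqrt p
\end{equation}
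if $\ell_1$ and $\ell_2$ are non-constant affine functions modulo $p$ with
distinct zeros. Indeed, $t\mapsto\Kl_3(\overline{\ell_i(t)};p)$ is the
trace function of a geometrically irreducible sheaf of weight $0$ and
bounded conductor, whose only point of wild ramification is the zero of
$\ell_i$ (see~\cite[Th.~4.1.1]{Ka}). The two sheaves are therefore not
geometrically isomorphic, and~\eqref{eq-corr} follows from the Riemann
Hypothesis over finite fields (see also~\cite{FKM}).

\subsection{Sums of root numbers}

The next result is a variant of~\cite[Prop.~1]{RY}. We include a proof,
since we need an additional twist and more general moduli.

\begin{proposition}\label{pr-dual}
Let $p$ be a prime, and let $\cQ$ be a set of squarefree multiples of $p$
in $[Q,2Q]$. For any integer $m$, any numbers $|\xi_q|\leq1$ and any
$D=\sum c_n\chi(n)$ of length at most $X$, where $X\geq1$, we have
$$
\sum_{q\in\cQ}\xi_q\sums_{\chi\bmod q}\varepsilon_\chi^4\chi(m)\overline D
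\ll\frac{Q^{2+o(1)}}p\Bigl(\frac{(Xp)^{1/2}}Q+\frac1{p^{1/4}}\Bigr)\|D\| .
$$
\end{proposition}

\begin{proof}
We may assume that $p\nmid m$. For primitive $\chi$ and all $n$, we have
$\varepsilon_\chi\bar\chi(n)=q^{-1/2}\sum_a\chi(a)e(an/q)$, so that
$$
\sums_{\chi\bmod q}\varepsilon_\chi^4\chi(m)\bar\chi(n)
=\sum_{a\bmod q}\kappa_q(ma)e\Bigl(\frac{an}q\Bigr).
$$
Let $\Phi\geq0$ be a Schwartz function with $\Phi\geq1$ on $[0,1]$ and
$\widehat\Phi$ supported in $[-1,1]$. By the Cauchy--Schwarz inequality,
our sum is at most $\|D\|\Sigma^{1/2}$ in modulus, where
$$
\Sigma=\sum_{n\in\Zz}\Phi\Bigl(\frac nX\Bigr)
\Bigl|\sum_{ps\in\cQ}\xi_{ps}\sum_{a\bmod ps}\kappa_{ps}(ma)
e\Bigl(\frac{an}{ps}\Bigr)\Bigr|^2 .
$$
The Poisson formula gives
$$
\Sigma\ll X\sum_{s,s'}\ \sum_{|l|\leq pss'/X}|C(s,s',l)|,\qquad
C(s,s',l)=\sum_{a's-as'=l}\kappa_{ps}(ma)\overline{\kappa_{ps'}(ma')},
$$
where $(a,a')\in\Zz^2$ is taken modulo translation by $(ps,ps')$.

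If $l=0$, the non-zero terms have $(a,s)=(a',s')=1$, hence $s=s'$ and
$a=a'$. They contribute $O(XQ^2/p)$ to $\Sigma$.

Let $l\neq0$ and put $s_0=(s,s')$. There are no solutions unless
$s_0\mid l$. In that case they form $s_0$ classes of the shape
$(a+ts,a'+ts')$, with $t$ running modulo $p$. On each class, the factors
$\kappa_s$ and $\kappa_{s'}$ in~\eqref{eq-crt} are constant. The functions
$a+ts$ and $a'+ts'$ have distinct zeros modulo $p$ unless $p\mid l$.
Hence~\eqref{eq-corr}, or the trivial bound when $p\mid l$, gives
$$
C(s,s',l)\ll Q^{o(1)}s_0\,p^{1/2}(p,l)^{1/2}.
$$
Since $p\nmid s_0$, the sum of this over non-zero multiples $l$ of $s_0$
is $\ll Q^{o(1)}p^{3/2}ss'/X$. As $s,s'\leq2Q/p$, we obtain
$\Sigma\ll XQ^2/p+Q^{4+o(1)}p^{-5/2}$.
\end{proof}

\section{Estimates for mollified sums}\label{sec-moll}

\subsection{Ratios of Euler products}

For complex $u$ and $v$, consider the formal series
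$$
R(u,v)=\sum_{l,m\geq1}
\frac{\lambda(l)\mu_\pi(m)\chi(lm)}{l^{1/2+u}m^{1/2+v}},
$$
and let $R^H(u,v)$ be its restriction to $H$-smooth $l$ and $m$.

\begin{lemma}\label{lm-ratio}
There is an integer $B\geq1$, depending only on $\pi$, with the following
properties.

\emph{(1)} If $\sigma=\Reel u>0$ and $\sigma'=\Reel v>0$, then
$$
\|R(u,v)\|\ll\Bigl(\frac\sigma{\sigma'}+\frac{\sigma'}\sigma\Bigr)^{2/3}
\Bigl(\frac{|u|}\sigma\Bigr)^B\Bigl(\frac{|v|}{\sigma'}\Bigr)^B .
$$

\emph{(2)} If $H\geq H_0$, $\Reel u=-1/H$ and $\Reel v=1/H$, then
$$
\|R^H(u,v)\|\ll(H|u|)^B(H|v|)^B .
$$
\end{lemma}

\begin{proof}
The coefficients are multiplicative. By Parseval's formula, the square of
the norm is a product over primes (over $p\leq e^H$ in the second case) of
the means of $|e^{Y_p(\zeta)}|^2$ on the circle $|\zeta|=1$, where
$$
Y_p(\zeta)=\sum_{k\geq1}\frac{a(p^k)}{kp^{k/2}}(p^{-ku}-p^{-kv})\zeta^k .
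$$
In both cases $Y_p\ll p^{-\delta}$ by~\eqref{eq-ram}, so each factor is
$O(1)$. The function $y=2\Reel Y_p$ has mean $0$, and the mean of $y^2$ is
twice that of $|Y_p|^2$. For large $p$ we have
$e^y\leq1+y+\frac{11}{20}y^2$. Hence the square of the norm is
$\ll\exp(\frac{11}{10}\mathsf d(u,v)^2)$, where
$$
\mathsf d(u,v)^2=\sum_n\beta(n)|n^{-u}-n^{-v}|^2,
$$
the sum being over $H$-smooth $n$ in the second case.

(1) By symmetry, assume that $\sigma\leq\sigma'$. Since
$(n^{-\sigma}-n^{-\sigma'})^2\leq n^{-2\sigma}-n^{-\sigma-\sigma'}$,
\eqref{eq-mertens} gives
$\mathsf d(\sigma,\sigma')^2\leq\log(\sigma'/\sigma)+O(1)$.
By~\eqref{eq-mertens2} we have
$\mathsf d(u,\sigma)^2\ll1+\log(|u|/\sigma)$, and likewise for $v$. The
triangle inequality for $\mathsf d$ implies
$$
\mathsf d(u,v)^2\leq\tfrac{11}{10}\mathsf d(\sigma,\sigma')^2
+22\,\mathsf d(u,\sigma)^2+22\,\mathsf d(v,\sigma')^2 .
$$
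The claim follows because $\frac12(\frac{11}{10})^2<\frac23$.

(2) The terms $n=p^k$ with $k>1/\delta$ are $\ll p^{-2k\delta}$, and they
contribute $O(1)$. For the others we have $n\leq e^{H/\delta}$, hence
$$
|n^{-u}-n^{-v}|^2\ll n^{-2/H}\min(1,|u-v|\log n)^2 .
$$
By~\eqref{eq-mertens2}, we get
$\mathsf d(u,v)^2\ll1+\log(1+H|u|+H|v|)$. This suffices, since
$H|u|\geq1$ and $H|v|\geq1$.
\end{proof}

\subsection{Products of smooth sums}

We fix $J=B+2$. For a smooth compactly supported function $w$ on $\Rr$,
put
$$
A[w]=\sum_n\frac{\lambda(n)\chi(n)}{\sqrt n}w(\log n),\qquad
M[w]=\sum_n\frac{\mu_\pi(n)\chi(n)}{\sqrt n}w(\log n),
$$
and $[w]_H=\max_{0\leq i\leq J}H^i\sup|w^{(i)}|$.

\begin{lemma}\label{lm-prod}
Let $w_1$ and $w_2$ be smooth and supported in $[-H_1,H_1]$ and
$[-H_2,H_2]$ respectively.

\emph{(1)} For all $H_1,H_2>0$, we have
$$
\|A[w_1]M[w_2]\|\ll\Bigl(\frac{H_1}{H_2}+\frac{H_2}{H_1}\Bigr)^{2/3}
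[w_1]_{H_1}[w_2]_{H_2}.
$$

\emph{(2)} If $H_1=H_2=H\geq H_0$, then uniformly for $X\in\Rr$ we have
$$
\|A[w_1(\cdot-X)]M[w_2]\|\ll[w_1]_H[w_2]_H .
$$
\end{lemma}

\begin{proof}
For $w$ supported in $[-H,H]$, let $\widetilde w(u)=\int w(x)e^{ux}dx$.
Then $w(x)=\frac1{2\pi i}\int\widetilde w(u)e^{-ux}du$ on any vertical
line. Integration by parts gives
$$
\widetilde w(u)\ll[w]_H\,H(H|u|)^{-J}\qquad(|\Reel u|=1/H).
$$
Coefficient by coefficient, we have
$$
A[w_1]M[w_2]=\frac1{(2\pi i)^2}\int_{(1/H_1)}\int_{(1/H_2)}
\widetilde w_1(u)\widetilde w_2(v)R(u,v)\,dv\,du .
$$
Minkowski's inequality and Lemma~\ref{lm-ratio}~(1) give the first bound.

For the second, write the variable of $A[w_1(\cdot-X)]$ as the product of
an $H$-smooth integer and an $H$-rough integer $m$. The polynomial
$M[w_2]$ is supported on $H$-smooth integers. Different values of $m$
therefore give disjoint supports, and
$$
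\|A[w_1(\cdot-X)]M[w_2]\|^2=\sum_{m\ H\text{-rough}}
\frac{|\lambda(m)|^2}m\,\|P(X-\log m)\|^2,
$$
where $P(x)$ is the restriction of $A[w_1(\cdot-x)]M[w_2]$ to $H$-smooth
integers. We have $P(x)=0$ for $x\leq-H$, and
$$
P(x)=\frac1{(2\pi i)^2}\int_{(-1/H)}\int_{(1/H)}
e^{ux}\widetilde w_1(u)\widetilde w_2(v)R^H(u,v)\,dv\,du .
$$
By Lemma~\ref{lm-ratio}~(2), $\|P(x)\|\ll e^{-x/H}[w_1]_H[w_2]_H$. We
conclude by splitting the range of $\log m$ into intervals of length $H$
and applying Lemma~\ref{lm-rough} to each.
\end{proof}

\subsection{Choosing the mollifiers}

Let $h\geq1$ and $\tau\geq1$, and put $\ell=h/100$. We define
$$
w_{h,\tau}(x)=
\begin{cases}
e^{-\tau x/\ell}V(x/\ell)&\text{if }x\geq0,\\
e^{-\tau x/\ell}V(\tau x/\ell)&\text{if }x\leq0,
\end{cases}
$$
and $A_{h,\tau}=A[w_{h,\tau}]$, $M_{h,\tau}=M[w_{h,\tau}]$. The function
$w_{h,\tau}$ is smooth and supported in $[-\ell,\ell]$, and
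$[w_{h,\tau}]_h\ll\tau^J$. Both polynomials have length at most
$e^{h/100}$.

\begin{lemma}\label{lm-inverse}
We have $\|M_{h,\tau}\|\ll\tau^Jh^{2/3}$ and
$\|A_{h,\tau}M_{h,\tau}-1\|\ll e^{-\tau/2}$.
\end{lemma}

\begin{proof}
For the first bound, apply Lemma~\ref{lm-prod}~(1) with $w_1(x)=V(2x)$ and
$H_1=\demi$, so that $A[w_1]=1$.

The coefficient of $\chi(n)$ in $A_{h,\tau}M_{h,\tau}$ is $1$ for $n=1$,
and $0$ for $1<n\leq e^{\ell/2}$. For every $n$, it is
$n^{-(\tau-1)/\ell}$ times the coefficient of $\chi(n)$ in
$A_{h,1}M_{h,1}$. Thus
$$
\|A_{h,\tau}M_{h,\tau}-1\|\leq e^{-(\tau-1)/2}\|A_{h,1}M_{h,1}\|,
$$
and the last norm is $O(1)$ by Lemma~\ref{lm-prod}~(1).
\end{proof}

\subsection{The main estimate}

Put $h_j=2^{-j}\cL$, and let $K$ be the largest integer with
$h_K\geq H_0$. For $1\leq k\leq K$, we define the truncated sum
$$
S_k(g)=\sum_{n\leq N}\frac{\lambda(n)\chi(n)}{\sqrt n}\,
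g\Bigl(1-\frac{\log n}\cL\Bigr)
\Bigl(1-V\Bigl(\frac{\log(N/n)}{h_k}\Bigr)\Bigr),
$$
which has length at most $Ne^{-h_k/2}$. We measure $g$ by
$$
|g|_J=\max_{0\leq i\leq J}\sup_{[0,2]}|g^{(i)}|,\qquad
\nu(g)=\cL|g(0)|+\max_{1\leq i\leq J}\sup_{[0,2]}|g^{(i)}| .
$$
Note that $|g|_J\ll\nu(g)$.

\begin{proposition}\label{pr-main}
Let $1\leq k<K$ and $\tau\geq1$, and put $A=A_{h_k,\tau}$ and
$M=M_{h_k,\tau}$. There is a set $\cG\subset\cF$ such that
\begin{equation}\label{eq-good}
\PP(\chi\notin\cG)\ll e^{-\tau},\qquad|AM|\geq\demi\ \text{ on }\cG,
\end{equation}
and such that for all smooth $g$ on $[0,2]$ we have
\begin{align}
\EE\bigl(\one_\cG\,|(S(g)-S_k(g))M|\bigr)&\ll\tau^{3J}2^{-k}\nu(g),
\label{eq-end}\\
\|S_k(g)M\|&\ll\tau^J2^{k(J+1)}|g|_J,\label{eq-bulk}\\
\EE\bigl(\one_\cG\,\cE|M|\bigr)&\ll
\tau^{3J}\bigl(2^{-k}+2^{k(J+1)}\cL^{-1}\bigr).\label{eq-err}
\end{align}
The polynomial $S_k(g)M$ has length at most $Ne^{-h_k/3}$. The implied
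constants do not depend on $k$, $\tau$ or $g$.
\end{proposition}

\begin{proof}
For $k\leq j<K$, put $\tau_j=\tau+j-k$, $A_j=A_{h_j,\tau_j}$ and
$M_j=M_{h_j,\tau_j}$. Let
$$
\cG=\{\chi\in\cF\,:\,|A_jM_j-1|\leq\demi\text{ for all }k\leq j<K\}.
$$
By Chebyshev's inequality, \eqref{LS2} and Lemma~\ref{lm-inverse}, the
complement has probability $\ll\sum_je^{-\tau_j}\ll e^{-\tau}$. This
proves~\eqref{eq-good}.

We have
$$
S(g)-S_k(g)=\sum_{k\leq j<K}D_j+D_K,
$$
where $D_j=S_{j+1}(g)-S_j(g)$ for $j<K$, and $D_K=S(g)-S_K(g)$. For $j<K$
we have $D_j=A[\phi_j(\cdot-\cL)]$, where $\phi_j(x)=0$ for $x\geq0$ and
$$
\phi_j(x)=g(-x/\cL)\bigl(V(x/h_j)-V(2x/h_j)\bigr)\qquad(x\leq0).
$$
This function is smooth and supported in $[-h_j,-h_j/4]$. On that
interval, $|g(-x/\cL)|\ll2^{-j}\nu(g)$, because $1/\cL\leq2^{-j}$. For
$1\leq i\leq J$, the $i$-th derivative of $g(-x/\cL)$ is at most
$h_j^{-i}2^{-ij}\nu(g)$ in modulus. Hence
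$[\phi_j]_{h_j}\ll2^{-j}\nu(g)$, and the two parts of Lemma~\ref{lm-prod}
give
$$
\|D_jM_j\|\ll\tau_j^J\,2^{-j}\nu(g),\qquad
\|A_jM\|\ll\tau_j^J\tau^J\,2^{2(j-k)/3}.
$$
The first product has length at most $Ne^{-h_j/4+h_j/100}\leq N$, and the
second has length at most $N^{1/100}$. On $\cG$ we have
$|D_jM|\leq2|D_jM_j||A_jM|$. By the Cauchy--Schwarz inequality
and~\eqref{LS2},
$$
\EE(\one_\cG|D_jM|)\ll(\tau+j-k)^{2J}\tau^J\,2^{-k}2^{-(j-k)/3}\nu(g).
$$
The sum of this over $j\geq k$ is $\ll\tau^{3J}2^{-k}\nu(g)$.

The polynomial $D_K$ is supported on $Ne^{-2H_0}\leq n\leq N$, where the
weight is $O(\nu(g)/\cL)$. Thus $\|D_K\|\ll\nu(g)/\cL$ by~\eqref{eq-RS}.
By Lemma~\ref{lm-inverse},
\begin{equation}\label{eq-M}
\|M\|\ll\tau^Jh_k=\tau^J2^{-k}\cL,
\end{equation}
so that $\EE|D_KM|\ll\|D_K\|\|M\|\ll\tau^J2^{-k}\nu(g)$. This
proves~\eqref{eq-end}.

Next, $S_k(g)=A[w]$, where $w(x)=0$ for $x\geq\cL$ and
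$$
w(x)=g(1-x/\cL)\bigl(1-V((\cL-x)/h_k)\bigr)\qquad(0\leq x\leq\cL).
$$
We extend $w$ by $g(1-x/\cL)V(x/\cL)$ for $x\leq0$. Then $w$ is smooth and
supported in $[-\cL,\cL]$, and $[w]_\cL\ll2^{kJ}|g|_J$.
Lemma~\ref{lm-prod}~(1) gives~\eqref{eq-bulk}. The length of $S_k(g)M$ is
at most $Ne^{-h_k/2+h_k/100}$.

Finally, apply~\eqref{eq-end}, \eqref{eq-bulk} and~\eqref{LS2} to the
constant function $g=1/\cL$, for which $\nu(g)=1$ and $|g|_J=1/\cL$. This
bounds the contribution of $|S(1)|/\cL$ to~\eqref{eq-err}. That of
$\Omega/\cL$ is $\ll\|M\|/\cL\ll\tau^J2^{-k}$ by~\eqref{eq-M}.
\end{proof}

Combining~\eqref{eq-end}, \eqref{eq-bulk} and~\eqref{LS2}, we also have
\begin{equation}\label{eq-total}
\EE\bigl(\one_\cG\,|S(g)M|\bigr)\ll\tau^{3J}2^{k(J+1)}\nu(g).
\end{equation}

\section{Upper bounds for the analytic rank}\label{sec-rank}

In this section we prove Theorem~\ref{th-rank}. Since~\eqref{eq-tail} is
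trivial for bounded $\rho$, we assume that $200\leq\rho\leq c\cL$. We take
$c$ so small that $10c\leq\delta/2$ and $|\gamma(w)|\geq\demi$ for
$|w|\leq c$. We apply Proposition~\ref{pr-main} with $k=1$ and
$\tau=\rho/200$, so that
$$
A=\sum_n\frac{\lambda(n)\chi(n)}{n^{1/2+\rho/\cL}}
V\Bigl(\frac{200\log n}\cL\Bigr).
$$

\subsection{A lower bound at one point}

Define
$$
f(x)=e^{\rho x}\bigl(1-V(200(1-x))\bigr)-1\quad(0\leq x\leq1),\qquad
f(x)=-1\quad(1\leq x\leq2).
$$
We have $f(0)=0$, and $f(x)=-1$ for $x\geq1-1/400$. Hence $f$ is smooth,
and $\nu(f)\ll\rho^Je^{\rho-\rho/400}$. By construction,
$$
\rho S(g_\rho)=e^\rho A+S(f).
$$
We also have $\nu(\rho g_{-\rho})\leq\rho^J$. Lemma~\ref{lm-afe},
\eqref{eq-err} and~\eqref{eq-total} now give
$$
(F(\rho)-F(0))M=e^\rho\gamma(\rho/\cL)AM+\cR,\qquad
\EE(\one_\cG|\cR|)\ll\rho^{4J}e^{\rho-\rho/400}.
$$
On $\cG$, the main term has modulus at least $e^\rho/4$. By Markov's
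inequality and~\eqref{eq-good}, we have
\begin{equation}\label{eq-lower}
|(F(\rho)-F(0))M|\geq e^\rho/8
\end{equation}
outside a set of probability $O(e^{-\rho/600})$.

\subsection{An upper bound in a disc}

For $|z|=10\rho$, we have $\nu(zg_z)\ll\rho^Je^{20\rho}$. The same three
results give
$$
\EE\Bigl(\one_\cG\int_0^1|(F(10\rho\,e(\theta))-F(0))M|\,d\theta\Bigr)
\ll\rho^{4J}e^{20\rho}.
$$
Outside a set of probability $O(e^{-\rho/200})$, the integral is therefore
at most $e^{21\rho}$. Since $M$ does not depend on $z$, Cauchy's formula
then gives
\begin{equation}\label{eq-upper}
|(F(z)-F(0))M|\leq2e^{21\rho}\qquad(|z|\leq5\rho).
\end{equation}

\subsection{Application of Jensen's formula}

Let $\chi$ satisfy~\eqref{eq-lower} and~\eqref{eq-upper}. The number
$n_\chi(\rho)$ counts the zeros of $F$ in $|z|\leq\rho$, and we may assume
that there is at least one. Applying~\eqref{eq-upper} at this zero, we
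find that $|F(0)M|\leq2e^{21\rho}$. Hence
$$
|F(z)M|\leq4e^{21\rho}\qquad(|z|\leq5\rho).
$$
By~\eqref{eq-lower}, there is $z_0\in\{0,\rho\}$ with
$|F(z_0)M|\geq e^\rho/16$. The disc $|z-z_0|\leq4\rho$ lies in
$|z|\leq5\rho$, and the zeros that we count satisfy $|z-z_0|\leq2\rho$. By
Jensen's formula,
$$
n_\chi(\rho)\log2\leq20\rho+\log64 .
$$
Since $\rho\geq200$, this gives $n_\chi(\rho)\leq30\rho$ and
proves~\eqref{eq-tail}.

It follows that $\PP(n_\chi(1)>t)\ll e^{-t/18000}$ for
$0\leq t\leq30c\cL$. This probability decreases with $t$, and it vanishes
once $t$ exceeds a fixed multiple of $\cL$. It is therefore $O(e^{-c't})$
for all $t\geq0$, with $c'>0$ depending only on $\pi$. After decreasing
$c$, we obtain~\eqref{eq-exp}. The last assertion of
Theorem~\ref{th-rank} follows by summing over dyadic ranges of $q$.\qed

\begin{proof}[Proof of Corollary~\ref{cor-surface}]
The analytic rank of $\mathcal A$ over $\Qq(\mu_q)$ is the sum of the
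analytic ranks of its twists by the primitive characters of conductor
dividing $q$. Apply Theorem~\ref{th-rank} to each cuspidal factor of the
$L$-function; these have degree at most $4$. The sum of the ranks over
conductors in $[Y,2Y]$ is then $O(Y^2)$. Each such character occurs for at
most $Q/Y$ values of $q\leq Q$, and we sum over $Y=2^i\leq Q$.
\end{proof}

\section{Non-vanishing of the central derivative}\label{sec-prop}

In this section we prove Theorem~\ref{th-prop}. Thus $d=4$, $N=Q^2$ and
$\cF=\cF_Q$. We apply Proposition~\ref{pr-main} with a large fixed integer
$k$, to be chosen later, and with $\tau=k^2$. We write $h=h_k$, so that
$e^h$ is a small fixed power of $Q$. The notation $o(1)$ refers to
$Q\to\infty$ with $k$ fixed. Put
$$
Y=\bigl(S_k(g_0)-\omega(\chi)\overline{S_k(g_0)}\bigr)M .
$$
By Lemma~\ref{lm-afe}, Proposition~\ref{pr-main} and~\eqref{LS2}, we have
\begin{equation}\label{eq-Y}
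\EE\bigl(\one_\cG\,|F'(0)M-Y|\bigr)\ll k^{6J}2^{-k}+o(1),\qquad
\EE|Y|^2\ll k^{4J}4^{k(J+1)}.
\end{equation}

\subsection{Choosing the moduli}

Let $0<\vartheta\leq1$, and let $\cP$ be the set of primes with
$h/10\leq\log p\leq(1+\vartheta)h/10$. Let $\cF'$ be the set of
$\chi\in\cF_Q$ whose conductor is squarefree and has exactly one prime
factor in $\cP$.

\begin{lemma}\label{lm-moduli}
There exist $\vartheta$ and $\eta>0$, depending only on $r$, such that for
every fixed $k$ we have $\PP(\cF')\geq\eta$ for all large $Q$.
\end{lemma}

\begin{proof}
Let $\sigma=\sum_{p\in\cP}1/p=\log(1+\vartheta)+o(1)$. Let $\varpi(q)$ be
the number of prime factors of $q$ in $\cP$. The indicator function of
$\varpi=1$ is at least $\varpi-\varpi(\varpi-1)$. The sum of
$\varphi^*(s)$ over squarefree $s\leq x$ coprime to $r$ is asymptotic to a
positive multiple of $x^2$, and the multiples of $p$ contribute
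$O(x^2/p)$. Summing over squarefree $q\in[Q,2Q]$ coprime to $r$, we
therefore get
$$
\sum_q\varphi^*(q)\varpi(q)\gg_r\sigma Q^2,\qquad
\sum_q\varphi^*(q)\varpi(q)(\varpi(q)-1)\leq4\sigma^2Q^2 .
$$
It suffices to take $\vartheta$ small in terms of $r$.
\end{proof}

\subsection{Computation of the first mollified moment}

\begin{lemma}\label{lm-first}
We have $\EE(\one_{\cF'}Y)=\PP(\cF')+o(1)$.
\end{lemma}

\begin{proof}
Write $S_k(g_0)M=\sum c_n\chi(n)$. We have $c_1=1$, which gives the main
term. For $(n,q)=1$, the orthogonality relations give
$$
\sums_{\chi\bmod q}\chi(n)=\sum_{l\mid(q,n-1)}\varphi(l)\mu(q/l).
$$
For $1<n\leq N$, it follows that
$$
\Bigl|\sum_{\chi\in\cF'}\chi(n)\Bigr|\leq\sum_{l\mid n-1}l\cdot\frac{2Q}l
\leq Q^{1+o(1)}.
$$
By~\eqref{eq-bulk} and the Cauchy--Schwarz inequality,
$\sum|c_n|\ll_k(Ne^{-h/3})^{1/2}=Qe^{-h/6}$. The terms $n>1$ thus
contribute $o(Q^2)$ to the sum over $\cF'$.

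It remains to bound the sum of $\omega(\chi)\overline{S_k(g_0)}M$ over
$\cF'$. By~\eqref{eq-M}, the sum of the moduli of the coefficients of $M$
is at most $e^{h/200}\|M\|\leq e^{h/200}Q^{o(1)}$. By~\eqref{eq-RS}, we
have $\|S_k(g_0)\|\ll\cL^{1/2}$. We expand $M$, insert~\eqref{eq-root},
and sort the moduli by their prime factor $p\in\cP$. Then we apply
Proposition~\ref{pr-dual} with $X=Q^2e^{-h/2}$. Since
$e^{h/10}\leq p\leq e^{h/5}$, the sum is
$$
\ll Q^{2+o(1)}e^{h/200}\bigl(e^{-3h/20}+e^{-h/40}\bigr)
\sum_{p\in\cP}\frac1p\ll Q^{2+o(1)}e^{-h/50},
$$
which is $o(Q^2)$.
\end{proof}

\subsection{The Cauchy--Schwarz inequality}

Let $\cZ$ be the set of $\chi\in\cG$ with $|F'(0)M|\leq\frac14$.
By~\eqref{eq-Y},
$$
\EE\bigl(\one_{\cF'\cap\cZ}|Y|\bigr)\leq\tfrac14\PP(\cF')
+O(k^{6J}2^{-k})+o(1).
$$
Recall that $\eta$ does not depend on $k$. If $k$ is large enough, then
Lemmas~\ref{lm-moduli} and~\ref{lm-first} show that
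$\EE(\one_{\chi\notin\cZ}|Y|)\geq\eta/2$ for large $Q$. The
Cauchy--Schwarz inequality and~\eqref{eq-Y} give
$$
\PP(\chi\notin\cZ)\gg k^{-4J}4^{-k(J+1)}.
$$
On the other hand, $\PP(\chi\notin\cG)\ll e^{-k^2}$ by~\eqref{eq-good}. We
may therefore fix $k$ and $\eta'>0$, depending only on $\pi$, such that
for all large $Q$
$$
\PP\bigl(\chi\in\cG\text{ and }|F'(0)M|>\tfrac14\bigr)\geq2\eta'.
$$
For these characters we have $\Lambda'(\demi,\pi\otimes\chi)\neq0$.

\subsection{End of the proof}

By Lemma~\ref{lm-afe}, \eqref{eq-err} and~\eqref{eq-total}, with $k$ now
fixed, we have
$$
\EE\Bigl(\one_\cG\int_0^1|(F(e(\theta))-F(0))M|\,d\theta\Bigr)\ll1 .
$$
By Markov's inequality, there is a constant $C$ such that, with
probability at least $\eta'$, this integral is at most $C$ and
$|F'(0)M|>\frac14$. For such a character, all Taylor coefficients of
$(F(z)-F(0))M$ at $0$ are at most $C$ in modulus. If $c>0$ is small enough
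in terms of $C$, then for $|z|\leq c$ we get
$$
|(F'(z)-F'(0))M|\leq C\sum_{n\geq2}nc^{n-1}\leq\tfrac14<|F'(0)M| .
$$
Hence $F$ is injective on this disc and $F'$ does not vanish there. This
gives $n_\chi(c)\leq1$. After decreasing $c$ if necessary, we obtain
Theorem~\ref{th-prop}.\qed

\end{document}
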